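\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\gl}{\operatorname{gl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
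\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Notation}[theorem]{Notation}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{EG}[theorem]{Example}

\begin{document}

\title[Gluing morphisms in all dimensions]{Gluing morphisms for moduli of stable pairs in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Koll\'ar's gluing construction for stable pairs works in families over a possibly non-reduced base, in every dimension and for all rational coefficients. This extends a theorem of Bejleri and Inchiostro on surfaces. Gluing data form a proper Deligne--Mumford stack, isomorphic to the stack of simultaneous partial normalizations of stable families, and the gluing morphism is finite and unramified, as it is for curves. As an application, we obtain a canonical stratification of the moduli stack of stable pairs whose strata are moduli stacks of normal pairs with an involution.
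\end{abstract}

\maketitle

\section{Introduction}

Much of the geometry of $\overline{\mathcal M}_g$ rests on the recursive structure of its boundary. A nodal curve is a pointed curve whose points have been identified in pairs, and Knudsen proved that the resulting clutching morphisms are finite and unramified \cite{Knu83}. In higher dimensions, Koll\'ar proved the analogous statement for closed points. Normalization is a bijection between stable pairs $(Y,\Delta_Y)$ and triples $(X,D+\Delta,\tau)$, where $(X,D+\Delta)$ is a normal stable pair and $\tau$ is a generically fixed point free involution of the normalization of $D$ preserving the different \cite[Theorem 5.13]{Kol13}.

There are two difficulties in turning this into a statement about moduli stacks. The first is that $\cO_Y$ is a kernel, namely the sheaf of functions on $X$ whose restriction to $D$ is $\tau$-invariant, and kernels need not commute with base change. The second is that from dimension three on, the local version of the statement is false. For example, glue copies of $\bA^2\times W$ in a cycle along the coordinate hyperplanes, and twist one identification by an infinitesimal automorphism $1+\epsilon\xi$ of the smooth affine variety $W$. A function $g$ on $W$ then lifts to first order only if $\xi(g)=0$.

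Bejleri and Inchiostro constructed gluing morphisms over arbitrary bases for normal surfaces with $\Delta=0$ \cite[Theorem 1.4]{BI21}. They asked for a generalization to higher dimensions, and for a functorial stratification of the boundary \cite[Remark 5.20]{BI21}. In this paper we give both, together with the full analogue of Knudsen's theorem.

\subsection{Gluing in families}
A \emph{gluing datum} over $B$ is a stable family $(X,D+\Delta)\to B$ with a birational involution $\tau$ of $D$ (Definition \ref{Def:datum}). We ask that $\tau$ satisfy Koll\'ar's hypotheses on each fiber, and that it be regular and preserve the different in codimension one on $D$, scheme-theoretically. As in \cite{BI21}, the last condition is phrased on the associated orbifold pair $(\cX,\cD)$. We also ask that $\cD$ be flat with reduced fibers, which is automatic when $\Delta=0$. The fibers of $X$ need not be normal, and $D$ need not have a simultaneous normalization.

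\begin{theorem}[Theorems \ref{Teo:gluing} and \ref{Teo:equivalence}]\label{thm:intro1}
Let $(X,D+\Delta,\tau)$ be a gluing datum of any dimension over a scheme $B$. Then there are a stable family $(Y,\Delta_Y)\to B$ and a finite morphism $\pi:X\to Y$ such that $\cO_Y\subset\pi_*\cO_X$ is the sheaf of functions whose restriction to $D$ is $\tau$-invariant. The construction commutes with arbitrary base change, and on fibers it is Koll\'ar's gluing.

Conversely, every simultaneous partial normalization of a stable family (Definition \ref{Def:spn}) comes from a unique gluing datum.
\end{theorem}

By the second part, our conditions on $\tau$ are necessary as well as sufficient.

\subsection{Moduli of gluing data}
Let $\cK_{n,\ba,v}$ be the moduli stack of stable pairs of dimension $n$, coefficients $\ba$ and volume $v$.

\begin{theorem}[Theorem \ref{Teo:stack}]\label{thm:intro2}
Gluing data with invariants $(n,\ba,v)$ form a proper Deligne--Mumford stack $\cG_{n,\ba,v}$, and the gluing morphism
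$$\gl:\cG_{n,\ba,v}\to\cK_{n,\ba,v}$$
is representable, finite and unramified. Its fiber over $(Y,\Delta_Y)$ is the set of unions of irreducible components of the double locus of $Y$.
\end{theorem}

In particular, the deformation space of a triple is a closed subspace of the deformation space of the glued pair. Theorem \ref{thm:intro2} and the converse in Theorem \ref{thm:intro1} go beyond \cite{BI21} already for surfaces.

\subsection{Applications to the boundary}
The number $\delta=(K_X+D+\Delta)^{n-1}\cdot D$ is locally constant on $\cG_{n,\ba,v}$. Let $\cG^{\delta,\circ}_{n,\ba,v}$ be the open substack where it has a given value and the fibers of $X$ are normal.

\begin{Cor}[Corollary \ref{Cor:strata}]
The morphisms $\cG^{\delta,\circ}_{n,\ba,v}\to\cK_{n,\ba,v}$ are locally closed embeddings, and their images form a finite stratification of $\cK_{n,\ba,v}$.
\end{Cor}

Thus Koll\'ar's bijection is an isomorphism of stacks on each stratum. When $\Delta=0$, we can also describe the stack of gluing data in terms of the glued variety alone.

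\begin{theorem}[Theorem \ref{Teo:double}]\label{thm:intro3}
For $\Delta=0$, gluing data over $B$ are equivalent to pairs $(\cY,\cC)$, where $\cY\to B$ is the orbifold of a stable family and $\cC\subset\cY$ is a family of double loci (Definition \ref{Def:double}).
\end{theorem}

We do not prove an analogue of Theorem \ref{thm:intro3} for $\Delta\neq0$.

\subsection{Earlier work and method}
Over a smooth curve one can apply Koll\'ar's theory to the total space, as in the proof of properness of the moduli space \cite[Chapter 2]{Kol23}. Posva treats families of surfaces over a DVR of mixed characteristic \cite{Pos21}. Deformations of semi-smooth varieties, for which gluing is a single pushout, are studied in \cite{FFP20}. Koll\'ar and Kov\'acs show that, for standard coefficients, flatness and stability are automatic in codimension at least three \cite{KK23}. Their theorem is local and starts from a scheme of finite type over the base, so it does not construct $Y$.

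The construction in \cite{BI21} is a sequence of pushouts, and it uses that the nodes of $D$ form a finite set in each fiber. We keep their orbifold point of view, but we construct $Y$ from its log canonical ring, by lifting invariant pluricanonical forms. Following an idea of Levine \cite{Lev83}, we take a root of a general form which has already been lifted to the previous order. On the resulting cyclic cover, the obstruction is a logarithmic form whose cohomology class is a residue. Strictness of the Hodge filtration shows that it is the residue of a logarithmic form, and this form corrects the lift.

\subsection{Outline}
Section \ref{Section:background} collects the results that we quote, and Section \ref{Section:data} defines gluing data. In Section \ref{Section:lifting} we lift invariant forms over Artin rings. Theorem \ref{thm:intro1} is proved in Section \ref{Section:gluing}, and the remaining results in Section \ref{Section:stack}.

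\subsection*{Conventions}
The ground field $k$ is algebraically closed of characteristic $0$, and base schemes are of finite type over $k$. An Artin ring $(A,\fm)$ is a local finite $k$-algebra, and the subscript $0$ denotes the closed fiber. Stable pairs may be disconnected, and marked divisors may be empty. An open subset of a family is \emph{big} if its complement has codimension at least $2$ in every fiber. References to \cite{BI21} use the numbering of the arXiv version.

\section{Background on stable families and gluing}\label{Section:background}

We first fix the notion of a stable family, and then recall gluing over a point.

\subsection{Stable families}\label{subsec:families}
Fix a vector $\ba=(a_i)$ of rational numbers in $(0,1]$, with least common denominator $r$. We put $r=1$ if $\ba$ is empty. Following \cite[Chapter 8]{Kol23}, a \emph{stable family} $(X,\Delta=\sum a_i\Delta_i)\to B$ is a flat projective morphism of pure relative dimension $n$ such that:
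\begin{itemize}
\item the $\Delta_i$ are K-flat relative Mumford divisors;
\item the fibers $(X_b,\Delta_b)$ are slc, with $K_{X_b}+\Delta_b$ ample;
\item for $j\in r\mathbb Z$, the sheaf $L_j=L_j^X:=\omega_{X/B}^{[j]}(j\Delta)$ is flat and commutes with base change.
\end{itemize}
Here $L_j$ is the pushforward of the evident line bundle on a big open set. \emph{All subscripts of $L$ will be multiples of $r$.} A flat coherent sheaf whose fibers are $S_2$ of pure dimension $n$ is the pushforward of its restriction to any big open set \cite[Section 3]{HK04}. We use this without further comment.

Stable families of volume $v$ form a proper Deligne--Mumford stack $\cK_{n,\ba,v}$ \cite[Chapter 8]{Kol23}. Disconnected fibers cause no trouble: volumes satisfy the descending chain condition \cite{HMX14}, so $v$ is a sum of volumes in only finitely many ways. We will need the following facts.

\begin{enumerate}
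\item[(F1)] A flat relative Mumford divisor is K-flat. The pushforward of a K-flat divisor by a finite morphism of flat projective families with $S_2$ fibers is K-flat, if it is a relative Mumford divisor. K-flat divisors are parametrized by a separated scheme \cite{Kol19}.
\item[(F2)] If $B$ is a smooth curve, a flat projective $(X,\Delta)\to B$ with $K_X+\Delta$ relatively ample is a stable family if and only if $(X,\Delta+X_b)$ is slc for all closed $b\in B$ \cite[Sections 2.1 and 2.5]{Kol23}.
\item[(F3)] An slc pair, and every union of its log canonical centers, is Du Bois and seminormal \cite[Theorem 5.14 and Section 7.1]{Kol13}. The centers include the components of the double locus and of the reduced part of the boundary.
\item[(F4)] If $Z\to B$ is flat with equidimensional Du Bois fibers, then $\omega_{Z/B}$ is flat and commutes with base change \cite[Corollary 1.5]{KK20}.
\end{enumerate}

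The \emph{orbifold} of a stable family is the Abramovich--Hassett stack \cite[Section 5]{AH11}
$$\cX=\Big[\spec_X\bigoplus_{i\in\mathbb Z}L_{ir}\Big/\mathbb G_m\Big].$$
It is flat over $B$ with $S_2$ fibers, and the coarse space map $\cX\to X$ is an isomorphism over a big open set. It carries a line bundle $\cL$ such that $\cL^{i}$ pushes forward to $L_{ir}$. The fibers of an \'etale chart of $\cX$ are \'etale in codimension one over the fibers of $X$, so they are slc pairs \cite[Corollary 2.43]{Kol13}.

\subsection{Gluing over a point}
Let $(X,D+\Delta)\to B$ be a stable family in which $D$ is a marked divisor of coefficient one, so that now $L_j=\omega^{[j]}_{X/B}(jD+j\Delta)$. On an open set $D^\circ\subset D$ which is dense in every fiber, we have the Poincar\'e residue isomorphism $\Res:L_j|_{D^\circ}\to\omega_{D^\circ/B}^{\otimes j}$. On the normalization $D^n_b$ of a fiber, the \emph{different} is defined by $L_m|_{D^n_b}=\omega^{[m]}_{D^n_b}(m\Diff)$ for divisible $m$. The pair $(D_b^n,\Diff)$ is lc \cite[Section 4.1]{Kol13}.

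\begin{Notation}
A \emph{birational involution} of $D$ is a $B$-involution $\tau$ of a fiberwise dense open subset, taken up to shrinking that subset. We let $\tau$ act on $L_j|_{D^\circ}\cong\omega_{D^\circ/B}^{\otimes j}$ by $(-1)^j\tau^*$. For a section $u$ of $L_j$ we put
$$\ob(u):=\Res u-(-1)^j\tau^*\Res u,$$
and we call $u$ \emph{invariant} if $\ob(u)=0$.
\end{Notation}

Let $Y$ be demi-normal and let $C$ be a union of components of its double locus. The \emph{partial normalization} of $Y$ along $C$ is $X=\spec_Y\cHom(I_C,\cO_Y)$. This is the demi-normal scheme which separates the two branches at the generic points of $C$, and at no other node. Its \emph{conductor} $D\subset X$ is the reduced preimage of $C$, which is generically a double cover of $C$.

\begin{theorem}[{\cite[Theorem 5.13 and Proposition 5.8]{Kol13}}]\label{Teo:Kollar}
Partial normalization is a bijection between
\begin{enumerate}
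\item stable pairs $(Y,\Delta_Y)$ with a union of components of the double locus, and
\item stable pairs $(X,D+\Delta)$ with a generically fixed point free involution $\tau$ of $(D^n,\Diff)$.
\end{enumerate}
Moreover, $H^0(Y,L_j^Y)$ is the space of invariant sections of $L_j^X$.
\end{theorem}

Koll\'ar states this for normal $X$. For the general case, apply his theorem to the normalization of $X$, using $\tau$ on $D^n$ and the involution which defines $X$ on the remaining conductor.

\section{Gluing data and simultaneous partial normalizations}\label{Section:data}

We now give family versions of the two sides of Theorem \ref{Teo:Kollar}.

\subsection{Gluing data}
Let $(X,D+\Delta)\to B$ be a stable family. We call $D$ \emph{admissible} if all the divisorial sheaves $L_j(-D)$ are flat and commute with base change. Equivalently, the closed substack $\cD\subset\cX$ which they define is flat with reduced fibers. Then $D$ is also flat with reduced fibers. If $\Delta=0$, admissibility is automatic by \cite[Corollary 3.6]{BI21}.

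\begin{Def}\label{Def:datum}
A \emph{gluing datum} over $B$ is a stable family $(X,D+\Delta)\to B$ with $D$ admissible, together with a birational involution $\tau$ of $D$, such that:
\begin{enumerate}
\item[(G1)] For every closed $b\in B$, the map $\tau_b$ extends to a generically fixed point free involution of $(D_b^n,\Diff)$.
\item[(G2)] For every Artin ring $A$ and every $\spec A\to B$, there are a big open substack $\cD'\subset\cD_A$ and a finite birational morphism $\nu:\overline\cD\to\cD'$, with $\overline\cD$ flat over $A$ and $\overline\cD_0$ reduced, such that $\tau$ and its action on $\cL$ extend to $(\overline\cD,\nu^*\cL)$.
\end{enumerate}
\end{Def}

Here birational means an isomorphism between dense open substacks. Gluing data are preserved by base change.

\begin{Remark}
The gluing data of \cite{BI21} satisfy these conditions. There $n=2$, $\Delta=0$, and $\tau$ acts on a simultaneous normalization $\cD^n$, preserving the union of the sections $\sigma_i$ over the nodes. One takes $\overline\cD=\cD^n$, since $\nu^*\cL\cong\omega_{\cD^n/B}(\sum\sigma_i)$ by \cite[Proposition 4.6]{BI21}.
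\end{Remark}

\subsection{Simultaneous partial normalizations}
If $\pi:X\to Y$ is a finite surjective morphism of flat $B$-schemes and $Y$ has reduced fibers, then $\cO_Y\to\pi_*\cO_X$ is injective on fibers. Hence it is injective with flat cokernel.

\begin{Def}\label{Def:spn}
A \emph{simultaneous partial normalization} of a stable family $(Y,\Delta_Y)\to B$ is a stable family $(X,D+\Delta)\to B$ with $D$ admissible, together with a finite surjective $B$-morphism $\pi:X\to Y$, such that:
\begin{enumerate}
\item[(P1)] $\pi_*\cO_X(-D)$ is contained in $\cO_Y$, so it is the ideal of a subscheme $C\subset Y$;
\item[(P2)] each $D_b\to C_b$ has degree two over every generic point of $C_b$;
\item[(P3)] the marked divisors of $\Delta_Y$ are the $\pi_*\Delta_i$.
\end{enumerate}
\end{Def}

\begin{Lemma}\label{Lemma:local}
Let $\pi$ satisfy (P1) and (P2), where $Y$ is only assumed to be flat and projective with reduced fibers. Then $C$ is flat with reduced fibers, and $\pi$ is an isomorphism over $Y\smallsetminus C$. Along a fiberwise dense open subset of $C$ the following hold.
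\begin{enumerate}
\item $D\to C$ is an \'etale double cover, with covering involution $\tau$.
\item $Y$ is \'etale locally $\{xy=0\}\times\bA^{n-1}_B$, its relative singular locus is $C$, and $X$ is the blowup of $C$.
\item $\omega_{Y/B}^{\otimes j}$ is the sheaf of invariant sections of $\pi_*\big(\omega_{X/B}(D)^{\otimes j}\big)$.
\end{enumerate}
In particular, for a simultaneous partial normalization, $L_j^Y$ is the sheaf of invariant sections of $\pi_*L_j^X$.
\end{Lemma}

\begin{proof}
The ideal $I=\pi_*\cO_X(-D)$ injects into $\pi_*\cO_X$ on each fiber, hence also into $\cO_Y$. So $C$ is flat, and $\cO_{C_b}\subset\pi_*\cO_{D_b}$ is reduced. Since $I$ is an ideal of both rings,
$$\cO_Y=\pi_*\cO_X\times_{\pi_*\cO_D}\cO_C.$$
Part (1) follows from (P2) and the fiberwise criterion for \'etaleness. Remove the image of the locus where $X$ or $D$ is not smooth over $B$. Then $Y$ is \'etale locally the union of two smooth $B$-schemes along a common smooth divisor, which gives (2). In these coordinates $\omega_{Y/B}$ is generated by the form which is $\frac{dx}x\wedge\gamma$ on one branch and $-\frac{dy}y\wedge\gamma$ on the other, where $\gamma$ is a volume form on $\bA^{n-1}$. This gives (3). The last assertion can be checked on a big open set.
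\end{proof}

\section{Lifting invariant pluricanonical forms}\label{Section:lifting}

The aim of this section is Proposition \ref{Prop:lifting}, the main step in the proof of Theorem \ref{thm:intro1}. It needs two lemmas on de Rham cohomology.

\subsection{Residues over an Artin ring}
Let $F$ be a finitely generated field of transcendence degree $n$ over $k$, or a finite product of such fields. Put $H(F):=\Omega^n_F/d\Omega_F^{n-1}$. This is the colimit of the groups $H^n_{dR}(V)$ over the smooth models $V$ of $F$. A divisorial valuation $E$ with residue field $\kappa$ has a residue map $\partial_E:H(F)\to H(\kappa)$. If we write the completion of $F$ as $\kappa(\!(x)\!)$ and fix a nonzero $\gamma\in\Omega_\kappa^{n-1}$, then
\begin{equation}\label{eqn:residue}
\partial_E\Big[\sum g_ix^i\,\frac{dx}x\wedge\gamma\Big]=[g_0\gamma].
\end{equation}
Indeed, the right side vanishes on exact forms, it is the Poincar\'e residue on forms with a simple pole, and every class has a representative with at most a simple pole.

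\begin{Lemma}\label{Lemma:residues}
Let $X$ be flat and of finite type over $A$, with $X_0$ reduced of pure dimension $n$ and with ring of rational functions $F$. Every rational relative $n$-form $\alpha$ on $X$ has a class $[\alpha]\in H(F)\otimes A$. It is $A$-linear in $\alpha$, lifts $[\alpha_0]$, and is compatible with birational maps over $A$. Let $\xi\in X$ be a point of codimension one.
\begin{enumerate}
\item Suppose that $X$ is smooth at $\xi$ and that $\alpha$ has at most a simple pole along a smooth relative divisor $D$ through $\xi$. Then $\partial_\xi[\alpha]=[\Res_D\alpha]$. In particular $\partial_\xi[\alpha]=0$ if $\alpha$ is regular at $\xi$.
\item Suppose that $X_0$ has a node at $\xi$ and that $\alpha\in\omega_{X/A,\xi}$. Let $T$ be the preimage of $\xi$ in the normalization of $X_0$, with its involution $\iota$. Then $(1+\iota^*)\partial_T[\alpha]=0$.
\end{enumerate}
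\end{Lemma}

\begin{proof}
Since $F$ is formally smooth, the ring of rational functions on $X$ is isomorphic to $F\otimes A$. This defines $[\alpha]$. Let $F'$ be $F$ or one of its completions, in which case we use continuous forms. Suppose that $\phi_0,\phi_1:F\otimes A\to F'\otimes A$ are $A$-algebra maps lifting $F\to F'$. Interpolate linearly between them on a transcendence basis, and extend by formal \'etaleness. We get a map $F\otimes A\to F'\otimes A[\lambda]$ which specializes to $\phi_0$ and $\phi_1$ at $\lambda=0,1$. Integration over $\lambda$ is a homotopy between the two maps of de Rham complexes.

So $[\alpha]$ is independent of the trivialization. Moreover, we may compute $\partial_E[\alpha]$ by \eqref{eqn:residue} from any expansion in $\Lambda(\!(x)\!)$, where $\Lambda=\kappa\otimes A$, which lifts an expansion on $X_0$.

In (1), the completed local ring is $\Lambda[\![x]\!]$ with $D=\{x=0\}$, and the claim follows. In (2), first extend the residue field of $\xi$ to that of $T$ if the two branches are conjugate. The completed local ring becomes $\Lambda[\![x,y]\!]/(xy-t)$ with $t\in\fm\Lambda$. The dualizing sheaf is generated by $\frac{dx}x\wedge\gamma=-\frac{dy}y\wedge\gamma$, and $\alpha$ is this generator times a series $g_0+\sum_{i>0}(g_ix^i+g_i'y^i)$. Substituting $y=t/x$ on one branch and $x=t/y$ on the other, we find the residues $[g_0\gamma]$ and $-[g_0\gamma]$.
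\end{proof}

\subsection{Logarithmic forms}
For a rational $j$-canonical form $w$ and a divisorial valuation $E$, put $\ell_E(w):=\ord_E(w)+j$. This is additive in products. In a finite field extension it is multiplied by the ramification index. We will always divide by that index, so that $\ell_E$ is unchanged by pullback.

A rational top degree form $w$ is \emph{logarithmic} if $\ell_E(w)\geq0$ for all $E$. Residues of logarithmic forms are logarithmic. We use the following results of Deligne (\cite{Del71}, see also \cite{PS08}), which hold over $k$ by the Lefschetz principle.
\begin{itemize}
\item If $V$ is smooth of dimension $n$, the logarithmic forms which are regular on $V$ map isomorphically onto the step $\mathrm{Fil}^nH^n_{dR}(V)$ of the Hodge filtration.
\item Pullback and residue maps are morphisms of mixed Hodge structures, the latter of type $(-1,-1)$. Such morphisms are strict for the Hodge filtration.
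\end{itemize}

\begin{Lemma}\label{Lemma:strict}
Let $W$ be normal and projective of pure dimension $n$, with ring of rational functions $F$. Let $\Sigma$ and $G$ be reduced divisors with no common component, let $\iota$ be a birational involution of $G$, and let $\eta$ be a logarithmic form on $G$. Suppose that there is a class $c\in H(F)$ with
$$(1+\iota^*)\partial_Gc=[\eta]\quad\text{and}\quad\partial_Ec=0\ \text{ for every prime divisor }E\subset W\text{ not in }\Sigma+G.$$
Then there is a logarithmic form $\beta$ on $W$, with poles only along $\Sigma+G$, such that $(1+\iota^*)\Res_G\beta=\eta$.
\end{Lemma}

\begin{proof}
Represent $c$ on a smooth dense open set $V$ disjoint from $\Sigma+G$. Let $E$ be the union of the remaining divisors in $W\smallsetminus V$. For small enough dense open sets $G^\circ\subset G$ and $E^\circ\subset E$, we have a morphism of mixed Hodge structures
$$\Phi=\big((1+\iota^*)\partial_G,\ \partial_E\big):H^n(V)\to\big(H^{n-1}(G^\circ)\oplus H^{n-1}(E^\circ)\big)(-1)$$
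with $\Phi(c)=([\eta],0)$. This element lies in $\mathrm{Fil}^n$. By strictness it equals $\Phi([\beta])$ for a logarithmic form $\beta$ regular on $V$. Logarithmic forms inject into cohomology, so $(1+\iota^*)\Res_G\beta=\eta$ and $\Res_E\beta=0$. The second equality says that $\beta$ has no pole along $E$.
\end{proof}

\subsection{The lifting argument}
Let $(X,D+\Delta,\tau)$ be a gluing datum over $A$. Let $V_j(A)\subset H^0(X,L_j)$ be the module of invariant sections. Then $V_j(k)=H^0(Y_0,L_j^{Y_0})$, where $Y_0$ is given by Theorem \ref{Teo:Kollar}. In what follows $\epsilon\in\fm$ is a nonzero element with $\fm\epsilon=0$. Condition (G2) is used only through the next lemma.

\begin{Lemma}\label{Lemma:poles}
Suppose that $u\in H^0(X,L_j)$ is invariant modulo $\epsilon$. Then $\ob(u)=\epsilon\, o$ for a rational $j$-canonical form $o$ on $D_0^n$ with $\operatorname{div}(o)+j\Diff\geq0$.
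\end{Lemma}

\begin{proof}
By (G2), $\ob(u)$ is a section of $\nu^*\cL^{j/r}$ on $\overline\cD$. It vanishes modulo $\epsilon$ at the generic points. Since $\overline\cD$ is flat with reduced fiber, it vanishes modulo $\epsilon$ everywhere, and equals $\epsilon\,o$ for a section $o$ on $\overline\cD_0$. The coarse space of the normalization of $\overline\cD_0$ is a big open subset of $D_0^n$. So for divisible $m$, the power $o^m$ is a section of $L_{jm}|_{D_0^n}=\omega_{D_0^n}^{[jm]}(jm\Diff)$.
\end{proof}

\begin{Prop}\label{Prop:lifting}
Choose $j_0\geq2$ with $H^1(X_0,L_j)=0$ for all $j\geq j_0$. Then for $j\geq j_0$, the module $V_j(A)$ is a direct summand of the free module $H^0(X,L_j)$, and $V_j(A)\otimes_Ak=V_j(k)$.
\end{Prop}

\begin{proof}
It suffices to show that $V_j(A)\to V_j(k)$ is surjective. Indeed, lifts of a basis then span a free direct summand of length $\operatorname{length}(A)\cdot\dim V_j(k)$, and by left exactness the length of $V_j(A)$ is at most this number.

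Choose an even $N\geq j$ such that $L_N^{Y_0}$ is a very ample line bundle. Let $s_0\in V_N(k)$ be general, with divisor $Z$ on $X_0$. Then $Z$ contains no component of $D_0$, of $\Delta_0$, or of the double locus of $X_0$. By Bertini, $(D_0^n,\Diff+Z|_{D_0^n})$ is lc.

\smallskip
\noindent\textbf{Claim.} \emph{Let $2\leq j\leq N$. Let $s\in H^0(X,L_N)$ lift $s_0$, let $u\in H^0(X,L_j)$, and assume that both are invariant modulo $\epsilon$. Assume also that either}
\begin{enumerate}
\item[(a)] \emph{$j=N$ and $u=s$, or}
\item[(b)] \emph{$s$ is invariant.}
\end{enumerate}
\emph{Then $u-\epsilon w$ is invariant for some $w\in H^0(X_0,L_j)$.}
\smallskip

The claim gives surjectivity by induction on the length of $A$. Suppose that $s_0$ and all elements of $V_j(k)$ have invariant lifts to $A/\epsilon$. These lift to sections over $A$, because $H^1$ vanishes. Case (a) makes the lift of $s_0$ invariant, and case (b) then does the same for the others. We prove the claim in four steps. Write $\ob(u)=\epsilon\,o$ as in Lemma \ref{Lemma:poles}.

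\emph{Step 1: the cyclic cover.} Let $X^*\subset X$ be the complement of $Z$, of the support of $\Delta$, and of a closed set of codimension two. We choose the last so that $X_0^*$ has only double normal crossings, and so that $X^*$ and $D$ are smooth along $D\cap X^*$. On $X^*$ the section $s$ generates $\omega_{X/A}(D)^{\otimes N}$. Let $\widetilde X\to X^*$ be the $\mu_N$-torsor of its $N$-th roots, and let $\widetilde D$ be the preimage of $D$. The line bundle $\omega_{\widetilde X/A}(\widetilde D)$ has a tautological generator $\sigma$ with $\sigma^N=s$. Put $\rho:=\Res\sigma$.

Then $\widetilde D$ is the torsor of $N$-th roots of $\Res s$. Since $N$ is even and $s$ is invariant modulo $\epsilon$, over $A/\epsilon$ there is a unique lift $\widetilde\tau$ of $\tau$ with $\widetilde\tau^*\rho=-\rho$. It is a birational involution of $\widetilde D$ commuting with $\mu_N$. As $\widetilde D\to D$ is \'etale, it extends uniquely to a lift of $\tau$ over $A$. Consider
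$$\alpha:=u\,\sigma^{1-j}\in H^0\big(\widetilde X,\omega_{\widetilde X/A}(\widetilde D)\big).$$
We have
\begin{equation}\label{eqn:eta}
(1+\widetilde\tau^*)\Res\alpha=\epsilon\,\eta,\qquad\eta=e\cdot o\,\rho_0^{1-j},
\end{equation}
where $e=1/N$ in case (a) and $e=1$ in case (b). In case (b) this holds because $\widetilde\tau^*\rho=-\rho$ over $A$. In case (a) we have $\alpha=\sigma$ and we can write $\widetilde\tau^*\rho=-\rho+\epsilon\eta$. Taking $N$-th powers gives $o=N\eta\rho_0^{N-1}$.

\emph{Step 2: $\eta$ is logarithmic.} Consider a divisorial valuation over $\widetilde D_0$, and let $E$ be its restriction to $D_0^n$. Let $\ld(E)$ be the log discrepancy of $E$ for $(D_0^n,\Diff)$, and put $h=\ord_E(Z)$. By the choice of $s_0$ we have $0\leq h\leq\ld(E)$. Lemma \ref{Lemma:poles} gives $\ell_E(o)\geq j\ld(E)$, while $\ell_E(\rho_0)=\ld(E)+h/N$. Therefore
$$\ell_E(\eta)\geq\ld(E)-\frac{j-1}N\,h\geq0.$$

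\emph{Step 3: $\eta$ is a residue.} Let $W$ be the normalization of $X_0$ in the ring $F$ of rational functions of $\widetilde X_0$. Let $\Sigma\subset W$ be the reduced preimage of $Z+\Delta_0$, and let $T$ be the preimage of the double locus of $X_0$. Let $G$ be the union of $T$ and the closure of $\widetilde D_0$. Define $\iota$ to be $\widetilde\tau_0$ on $\widetilde D_0$, and the involution exchanging the branches of $\widetilde X_0$ on $T$. Extend $\eta$ by zero on $T$.

The generic point of every prime divisor outside $\Sigma$ lies over $X^*$. So Lemma \ref{Lemma:residues} and \eqref{eqn:eta} give
$$(1+\iota^*)\partial_G[\alpha]=[\eta]\otimes\epsilon,\qquad\partial_E[\alpha]=0\quad\text{for }E\not\subset\Sigma+G.$$
Apply to $[\alpha]\in H(F)\otimes A$ a $k$-linear functional on $A$ which sends $\epsilon$ to $1$. The resulting class satisfies the hypotheses of Lemma \ref{Lemma:strict}. We obtain a logarithmic form $\beta$ on $W$, with poles only along $\Sigma+G$, such that
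\begin{equation}\label{eqn:beta}
(1+\iota^*)\Res_G\beta=\eta.
\end{equation}
The group $\mu_N$ commutes with $\iota$, and it acts on $\eta$ and on $\sigma_0^{1-j}$ by the same character. After projecting to an eigenspace, we may assume that it acts on $\beta$ by this character too.

\emph{Step 4: the correction.} The form $w:=e^{-1}\beta\sigma_0^{j-1}$ is fixed by $\mu_N$, so it is a rational section of $L_j$ on $X_0$. By \eqref{eqn:beta} along $\widetilde D_0$, it satisfies $\ob(w)=o$. It remains to see that $w$ is regular. Since $L_j$ is $S_2$, we check this in codimension one.

By \eqref{eqn:beta} along $T$, the residues of $\beta$ on the two branches of a node are opposite. So $\beta$ is a section of $\omega_{\widetilde X_0}(\widetilde D_0)$, and $w$ is regular on $X_0^*$. Now let $E$ be a component of $Z+\Delta_0$, with coefficient $h$ in $Z$ and $\theta$ in $\Delta_0$. Then $\ell_E(\sigma_0)=1-\theta+h/N$. Since $\beta$ is logarithmic and $j\geq2$,
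$$\ell_E(w)\geq(j-1)\Big(1-\theta+\frac hN\Big)=j(1-\theta)-1+\Big(\theta+\frac{(j-1)h}N\Big)>j(1-\theta)-1.$$
As $j\theta$ is an integer, we get $\ell_E(w)\geq j(1-\theta)$. This says that $\ord_E(w)\geq-j\theta$, as required.
\end{proof}

\section{Gluing families of stable pairs}\label{Section:gluing}

In this section we prove Theorem \ref{thm:intro1}. Subsection \ref{subsec:glue} constructs the glued family, and Subsection \ref{subsec:converse} shows that (G2) is necessary.

\subsection{The glued family}\label{subsec:glue}
Let $(X,D+\Delta,\tau)$ be a gluing datum, with structure map $f:X\to B$. By Serre vanishing, there is a $j_0\geq 2$ such that for $j\geq j_0$ the sheaf $L_j$ has no higher cohomology on any fiber. Let $\cV_j\subset f_*L_j$ be the subsheaf of invariant sections.

\begin{Lemma}\label{Lemma:subbundle}
For $j\geq j_0$, the sheaf $\cV_j$ is a subbundle of the vector bundle $f_*L_j$, and its formation commutes with base change.
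\end{Lemma}

\begin{proof}
By faithful flatness, we may replace $B$ by the spectrum of its completed local ring $(R,\fm)$ at a closed point. An open subset of $D$ containing the generic points of $D_0$ is dense in every fiber, by semicontinuity of the fiber dimension of its complement. It is then schematically dense, because $D$ is flat with reduced fibers.

Choose such an open set $D^\circ$ which is affine and $\tau$-invariant, and on which $\Res$ is defined. We must study the kernel of $\ob:Q\to P$, where $Q=H^0(X,L_j)$ is finite free and $P=H^0(D^\circ,\omega_{D/R}^{\otimes j})$ is flat.

By Proposition \ref{Prop:lifting}, the $V_j(R/\fm^i)$ form a compatible system of direct summands of $Q/\fm^iQ$. Their limit is a direct summand $V\subset Q$ with $\ob(V)\subset\bigcap_i\fm^iP$. By Krull's theorem an element of this intersection vanishes near the closed fiber of $D^\circ$, so it is zero by schematic density. The induced map $Q/V\to P$ is injective modulo $\fm$. Writing $P$ as a filtered colimit of finite free modules, we see that it is a colimit of split injections. So it stays injective after any base change, and $V$ is universally the kernel of $\ob$.
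\end{proof}

\begin{theorem}\label{Teo:gluing}
Let $(X,D+\Delta,\tau)$ be a gluing datum over $B$. There are a stable family $(Y,\Delta_Y)\to B$ and a simultaneous partial normalization $\pi:X\to Y$ with covering involution $\tau$. The sheaf $\cO_Y$ consists of the invariant sections of $\pi_*\cO_X$. The construction commutes with base change, and over $\spec k$ it is that of Theorem \ref{Teo:Kollar}.
\end{theorem}

\begin{proof}
For a closed point $b$, write $Y_b$ for the gluing of the fiber. By Lemma \ref{Lemma:subbundle}, $\cV_j\otimes k(b)=H^0(Y_b,L_j^{Y_b})$ for $j\geq j_0$. So for divisible $m$, the bundle $\cV_m$ generates the relatively ample line bundle $L_m$ near $X_b$. Since $B$ is quasi-compact, one $m\geq j_0$ works for all $b$. The morphism $X\to\mathbb P(\cV_m)$ is then finite. Hence $\bigoplus_{j\geq j_0}f_*L_j$ is a finite module over $\operatorname{Sym}\cV_m$, and so is its submodule $\bigoplus_{j\geq j_0}\cV_j$. Put
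$$Y:=\operatorname{Proj}_B\Big(\cO_B\oplus\bigoplus_{i>0}\cV_{im}\Big),$$
and let $M_j$ be the coherent sheaf associated to $\bigoplus_{i\gg0}\cV_{j+im}$.

By Lemma \ref{Lemma:subbundle}, $Y$ and the $M_j$ are flat and commute with base change. Their closed fibers are $Y_b$ and $L_j^{Y_b}$. By openness, all fibers of $Y$ are reduced, and all fibers of $Y$ and $M_j$ are $S_2$. The inclusion of graded algebras gives a finite surjective morphism $\pi:X\to Y$.

If $s$ is a local section of $\cV_m$, a fraction $u/s^i$ is invariant on $\{s\neq0\}$ exactly when $s^eu$ is invariant for $e\gg0$. So $M_j$ is the sheaf of invariant sections of $\pi_*L_j$. For $j=0$ this describes $\cO_Y$ and gives (P1). Condition (P2) holds for the fibers $Y_b$. Thus Lemma \ref{Lemma:local} applies. The involution $\tau$ acts over $C$, so it is the covering involution.

The morphism $\pi$ is an isomorphism near the generic points of the fibers of $\Delta_i$. So the $\pi_*\Delta_i$ are relative Mumford divisors, and they are K-flat by (F1). Put $\Delta_Y=\sum a_i\pi_*\Delta_i$. By Lemma \ref{Lemma:local}, $M_j$ agrees with $\omega_{Y/B}^{[j]}(j\Delta_Y)$ on a big open set, hence everywhere. So these sheaves are flat and commute with base change. Finally, every fiber of $Y$ is demi-normal, and its log canonical divisor is $\mathbb Q$-Cartier and pulls back to that of the fiber of $X$. So every fiber is a stable pair.
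\end{proof}

\subsection{The converse}\label{subsec:converse}

\begin{theorem}\label{Teo:equivalence}
The construction of Theorem \ref{Teo:gluing} is an equivalence between gluing data over $B$ and stable families over $B$ equipped with a simultaneous partial normalization.
\end{theorem}

\begin{proof}
Let $\pi:X\to Y$ be a simultaneous partial normalization, with covering involution $\tau$. By Lemma \ref{Lemma:local}, $Y$ is the Proj of the algebra of invariant sections. So we only have to show that $(X,D+\Delta,\tau)$ is a gluing datum. Condition (G1) holds by Theorem \ref{Teo:Kollar}. For (G2) we may assume that $B=\spec A$.

The inclusions $\pi_*L_j^X(-D)\subset L_j^Y\subset\pi_*L_j^X$ define a finite morphism $\cX\to\cY$ and a closed substack $\cC\subset\cY$ with preimage $\cD$. As in Lemma \ref{Lemma:local}, $\cC$ is flat with reduced fiber. Let $\Gamma\subset\cD\times_\cC\cD$ be the schematic closure of the graph of $\tau$. It is finite and birational over $\cD$, and exchanging the factors extends $\tau$. The action on $\cL$ extends too, because $\cL$ is pulled back from $\cY$. So it suffices to prove that
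\begin{center}
\emph{$\Gamma$ is flat with reduced fiber over every codimension one point of $\cC$.}
\end{center}

Pass to an \'etale chart of $\cY$, and write $X,Y,D,C$ for the resulting schemes. Choose $n-2$ functions on $Y$ which give a transcendence basis of the residue field of the point. After base change to the geometric generic point $\spec\kappa$ of $\bA^{n-2}$, we have families of surfaces over $\Lambda=\kappa\otimes A$. Let $S$ be the completed local ring of $C$ at our point. Let $R=\prod R_p$ be the product of the completed local rings of $D$ above it.

By (F3) the curves $C_0$ and $D_0$ are seminormal, so they are formally unions of coordinate axes. Moreover, $D_0$ is smooth or nodal at each $p$. Indeed, each point of the normalization of $X_0$ lies on at most two branches of the reduced boundary, conductor included \cite[Theorem 2.31]{Kol13}. As $X_0$ is $S_2$, its local components at $p$ therefore form a chain or a cycle, and the branches of $D_0$ are free ends.

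For a branch $\fb$ of $D_0$, choose $z_\fb\in S$ whose reduction is a uniformizer on the image of $\fb$ and zero on the other branches of $C_0$. Call a node \emph{paired} if $\tau$ sends its two branches to the two branches at a single point.

\emph{Step 1: coordinates at a node.} Let $\rho$ be the residue of a generator of $\cL$ on $Y$, so that $\tau^*\rho=\pm\rho$. We claim that $\rho$ generates $\omega_{D/\Lambda}^{\otimes r}$ at each node $p$. Since $X$ and $D$ are Cohen--Macaulay over $\Lambda$, duality gives a surjection $\omega_{X/\Lambda}(D)\to\omega_{D/\Lambda}$. Let $\theta$ lift a generator. Then $\theta^r$ is a section of $\cL$, so $(\Res\theta)^r=g\rho$ with $g\in R_p$. On each branch of $D_0$ the left side has a pole of order $r$. The pole of $\rho$ has order at most $r$, because the different is a boundary. So $g$ is a unit, which proves the claim.

Write $R_p=\Lambda[\![x,y]\!]/(xy-t_p)$ with $t_p\in\fm\Lambda$. Extracting an $r$-th root of a unit, we get
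$$\rho=c\Big(\Big(1+\sum_{i>0}(g_ix^i+g'_iy^i)\Big)\frac{dx}x\Big)^r,\qquad c\in\Lambda^\times.$$
Put $h=\sum(g_ix^i-g_i'y^i)/i$ and replace $(x,y)$ by $(x\exp h,\,y\exp(-h))$. Then $xy=t_p$ still holds, and $\rho=c\,(dx/x)^r$. We use such coordinates at every node.

Suppose that $\tau$ sends a branch at a node, with coordinate $x$, to a branch at a node, with coordinate $x'$. Then $\tau^*(dx'/x')$ is a $\Lambda^\times$-multiple of $dx/x$. Both have residue $1$, so they are equal. Hence
\begin{equation}\label{eqn:linear}
\tau^*x'\in\Lambda^\times x,\qquad\text{and}\qquad\tau^*x=-x\ \text{ if the branch is sent to itself.}
\end{equation}

\emph{Step 2: $\tau$ is regular at a paired node.} Suppose that $\tau$ sends the branches at $p$ to those at $q$. If $q\neq p$, then $S$ surjects onto $R_p$ and $R_q$ with the same kernel, so $\tau$ identifies these rings. If $q=p$ and the branches are exchanged, then $R_p$ is free of rank two over $\Lambda[\![z_\fb]\!]$, and $\tau$ is the involution $g\mapsto\operatorname{tr}(g)-g$. If $q=p$ and each branch is preserved, then $\tau$ is $(x,y)\mapsto(-x,-y)$ by \eqref{eqn:linear}.

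\emph{Step 3: $t_p=0$ at an unpaired node.} Let $J\subset\Lambda$ be the ideal generated by the $t_p$ of all unpaired nodes, and let $p$ be one of them. Label its branches $\fb_1,\fb_2$, with coordinates $x,y$, so that $\tau\fb_1\neq\fb_1$. Then $z:=z_{\fb_1}$ reduces to a uniformizer on $\fb_1$ and on $\tau\fb_1$, and to zero on all other branches. In $R_p$ we have
$$z=c_0+\sum_{i>0}(c_ix^i+c_i'y^i),\qquad c_1\in\Lambda^\times.$$
In the expansion of $z$ on $\fb_2$, the coefficient of $y^{-1}$ is $c_1t_p$. This expansion is the pullback by $\tau$ of the expansion on $\tau\fb_2$. Let $q$ be the center of $\tau\fb_2$. There are three cases.
\begin{itemize}
\item If $q=p$, then $\tau\fb_2=\fb_2$. Invariance under $y\mapsto-y$ gives $c_1t_p=0$.
\item If $q$ is a smooth point, then $S\to R_q$ is surjective and $z$ maps into $\fm R_q$. After changing $z$ by an element of $\fm S$, it vanishes in $R_q$, hence on $\fb_2$. Again $c_1t_p=0$.
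\item If $q\neq p$ is a node, then it is unpaired, and neither of its branches is $\fb_1$ or $\tau\fb_1$. So $z$ maps into $\fm R_q$, and the polar part of $z$ on $\tau\fb_2$ has coefficients in $\fm t_q\Lambda$. By \eqref{eqn:linear}, $c_1t_p\in\fm J$.
\end{itemize}
Thus $J\subset\fm J$, and so $J=0$.

\emph{Step 4: conclusion.} Form $\overline R$ from $R$ by replacing each unpaired node with $\Lambda[\![x]\!]\times\Lambda[\![y]\!]$, as Step 3 allows. This ring is flat with reduced fiber. A smooth factor with branch $\fb$ equals $\Lambda[\![z_\fb]\!]$ if $\tau\fb\neq\fb$, and is free of rank two over it otherwise. Together with Step 2, this shows that $\tau$ preserves $\overline R$.

The completed ring of $\Gamma$ is the subring of $\overline R$ generated by $R$ and $\tau^*R$. The idempotents of these two rings separate the factors of $\overline R$, since $\tau$ sends the branches of an unpaired node to different points. Each factor is a quotient of $R$. So the subring is all of $\overline R$.
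\end{proof}

\section{The stack of gluing data and the boundary strata}\label{Section:stack}

We now pass to moduli. Write $\cK=\cK_{n,\ba,v}$, and let $\cG=\cG_{n,\ba,v}$ be the category fibered in groupoids of gluing data of dimension $n$ and volume $v$ in which $\Delta$ has coefficients $\ba$. Theorem \ref{Teo:gluing} defines $\gl:\cG\to\cK$.

\subsection{The stack $\cG_{n,\ba,v}$}

\begin{theorem}\label{Teo:stack}
The category $\cG$ is a proper Deligne--Mumford stack, and $\gl$ is representable, finite and unramified. Its fiber over a closed point $(Y,\Delta_Y)$ is the set of unions of components of the double locus of $Y$.
\end{theorem}

\begin{proof}
By Theorem \ref{Teo:equivalence}, we may regard the objects of $\cG$ as simultaneous partial normalizations. There are three things to check.

\emph{$\cG$ is a separated Deligne--Mumford stack of finite type.} It suffices to show that $\cG\to\cK_{n,(1,\ba),v}\times\cK$ is representable, separated and of finite type. So fix stable families $(X,D+\Delta)$ and $(Y,\Delta_Y)$ over $B$, and an $m>0$ such that $L_m^X$ and $L^Y_m$ are invertible.

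Up to twisting by $L_m^X$, admissibility of $D$ concerns finitely many sheaves. By Koll\'ar's theorem on hulls \cite{Kol08}, it is represented by a locally closed decomposition of $B$. A simultaneous partial normalization satisfies $\pi^*L_m^Y\cong L_m^X$, so its graph has one of finitely many Hilbert polynomials. Morphisms with such graphs are parametrized by a quasi-projective $B$-scheme.

On this scheme, finiteness of $\pi$ is an open condition. So is surjectivity, which means that $\cO_Y\to\pi_*\cO_X$ is injective on fibers. Condition (P1) says that a map to the flat sheaf $\pi_*\cO_X/\cO_Y$ vanishes, so it is closed. Once it holds, $C$ is flat with reduced fibers. As $Y_b$ is nodal in codimension one, $D_b\to C_b$ has degree at most two over each generic point. Hence (P2) is the open and closed condition $\deg D_b=2\deg C_b$, with degrees taken for $L_m^Y$. Finally, (P3) is closed by (F1).

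\emph{$\gl$ is representable and unramified.} Fix $(Y,\Delta_Y)$ over an Artin ring. We claim that a simultaneous partial normalization is determined, up to unique isomorphism, by the support of $C$. By Lemma \ref{Lemma:local}, on a big open set $X$ is the blowup of the part of the relative singular locus with that support. The algebra $\pi_*\cO_X$ is the pushforward from this open set, and the marked divisors are the closures of their restrictions to it. This proves the claim. So a point of the fiber of $\gl$ has no automorphisms, and has at most one lift along any deformation of $(Y_0,\Delta_{Y_0})$. The description of the closed fibers is Theorem \ref{Teo:Kollar}.

\emph{$\gl$ is proper.} Let $(B,0)$ be a pointed smooth curve, and let $(Y,\Delta_Y)\to B$ be a stable family with a simultaneous partial normalization over $B\smallsetminus0$. By (F2), $Y$ is demi-normal. The closure of $C$ is a union of components of the double locus of $Y$. Let $\pi:X\to Y$ be the partial normalization along it, with conductor $D$, and let $\Delta$ be the strict transform of $\Delta_Y$. This extends the given object. We have
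$$K_X+D+\Delta+X_0=\pi^*(K_Y+\Delta_Y+Y_0),$$
so $(X,D+\Delta)\to B$ is a stable family by (F2).

On an \'etale chart of $\cX$, the union $\cD\cup\cX_0$ is seminormal by (F3). Hence the schematic intersection $\cD\cap\cX_0$ is reduced, and $D$ is admissible. The morphism $\pi$ is finite and surjective, and the closed conditions (P1)--(P3) hold over $B\smallsetminus0$, hence over $B$. This verifies the valuative criterion.

A representable, proper and unramified morphism is finite. Since $\cK$ is proper, so is $\cG$.
\end{proof}

\subsection{The boundary strata of $\cK_{n,\ba,v}$}
Let $\cG^\delta\subset\cG$ be the open and closed substack where $(K_X+D+\Delta)^{n-1}\cdot D=\delta$. Only finitely many of these are nonempty. Let $\cG^{\delta,\circ}\subset\cG^\delta$ be the open substack where the fibers of $X$ are normal. For a stable pair $(Y,\Delta_Y)$, let $\delta(Y)$ be the value of $\delta$ on its normalization.

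\begin{Cor}\label{Cor:strata}
The function $\delta(Y)$ is upper semicontinuous on $\cK$. The morphism $\cG^{\delta,\circ}\to\cK$ is a locally closed embedding onto the locus $\delta(Y)=\delta$.
\end{Cor}

\begin{proof}
Each component of the conductor has positive degree. So on the fiber of $\gl$ over $Y$, the function $\delta$ has maximum $\delta(Y)$, and attains it only at the normalization. The locus $\delta(Y)>\delta$ is therefore the union of the images of the $\cG^{\delta'}$ with $\delta'>\delta$. It is closed by Theorem \ref{Teo:stack}.

Let $\mathcal U$ be its complement. The preimage of $\mathcal U$ in $\cG^\delta$ is $\cG^{\delta,\circ}$. The morphism $\cG^{\delta,\circ}\to\mathcal U$ is finite and unramified, and its closed fibers have at most one point. So it is a closed embedding.
\end{proof}

\subsection{Families of double loci}
In this subsection $\Delta=0$ and $r=1$. The orbifold $\cY$ of a stable family then has $\cL=\omega_{\cY/B}$.

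\begin{Def}\label{Def:double}
A \emph{family of double loci} is a closed substack $\cC\subset\cY$ which is flat over $B$, has reduced fibers of pure codimension one, and agrees with the relative singular locus near the generic points of its fibers. Here the singular locus is defined by the $n$-th Fitting ideal of $\Omega_{\cY/B}$.
\end{Def}

\begin{theorem}\label{Teo:double}
For $\Delta=0$, the stack $\cG$ is isomorphic to the stack of pairs $(\cY,\cC)$, where $\cY$ is the orbifold of a stable family of dimension $n$ and volume $v$, and $\cC\subset\cY$ is a family of double loci.
\end{theorem}

\begin{proof}
Given a simultaneous partial normalization, the sheaves $\pi_*L_j^X(-D)\subset L_j^Y$ define a substack $\cC\subset\cY$. It is a family of double loci by Lemma \ref{Lemma:local} and its proof.

Conversely, let $\cC$ be a family of double loci, with ideal $I$. Near a generic point of a fiber of $\cC$, the family is \'etale locally $\{xy=t\}$, with $t$ a function on $\bA_B^{n-1}$. The relative singular locus is a closed subscheme of $\{t=0\}\subset\bA_B^{n-1}$. It is flat and contains a whole fiber, so $t=0$. Hence on a big open set, $\cA:=\cHom(I,\cO_\cY)$ is the algebra which separates the two branches along $\cC$. As $\cA$ is the pushforward from this open set, it is an algebra everywhere.

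We show that $\cA$ is flat with $S_2$ fibers. On an \'etale chart, let $Z=\cY\sqcup_\cC\cY$. As an $\cO_\cY$-module, $\cO_Z=\cO_\cY\oplus I$. So $Z$ is flat, with fibers $\cY_b\sqcup_{\cC_b}\cY_b$. These are Du Bois by (F3) and the Mayer--Vietoris triangle for the Du Bois complex. By (F4), $\omega_{Z/B}$ is flat with $S_2$ fibers. Finite duality gives
$$\omega_{Z/B}=\omega_{\cY/B}\oplus\cHom(I,\omega_{\cY/B})=\cL\oplus(\cA\otimes\cL),$$
and the assertion follows.

Put $\cX=\spec_\cY\cA$, and let $\cD\subset\cX$ be cut out by $I$. Let $(X,D)$ be the coarse spaces. Their fibers are partial normalizations of the fibers of $Y$, with their conductors. The pushforwards of $\cA\otimes\cL^j$ and $I\otimes\cL^j$ to $X$ are flat with $S_2$ fibers. They agree with $L_j^X$ and $L_j^X(-D)$ on a big open set, hence everywhere. So $D$ is flat, and $(X,D)$ is a stable family with $D$ admissible. The morphism $X\to Y$ is a simultaneous partial normalization.

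The two constructions commute with base change. They are inverse to each other on a big open set, hence everywhere.
\end{proof}

The following local example shows why Definition \ref{Def:double} is made on the orbifold.

\begin{EG}
Over $k[\epsilon]/(\epsilon^2)$, consider $\cY=[\{x^2=zy^2+\epsilon y\}/\mu_3]$, where $\mu_3$ acts on $(x,y,z)$ with weights $(1,2,1)$. The action is free away from the origin, and it is faithful on the generator $\frac{dy\wedge dz}x$ of the dualizing sheaf. So $\cY$ is the orbifold of its coarse space.

Where $z\neq0$ the equation reads $x^2=z(y+\frac\epsilon{2z})^2$, so the relative singular locus is $x=0$, $y=-\frac\epsilon{2z}$. Its closure has coordinate ring $k[\epsilon][z]\oplus k\cdot\frac\epsilon z$, which is not flat. The ring of invariants is $k[\epsilon][z^3]$, which is flat with reduced fiber. Thus flatness of the double locus in the coarse space does not imply its flatness in $\cY$.
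\end{EG}

\end{document}
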